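# HARD SPANNING SURFACE PROBLEMS ON HYPERBOLIC KNOTS AND LINKS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

How hard is it to find the simplest surface bounded by a knot? When the ambient 3-manifold is part of the input, Agol, Hass and Thurston [1] showed that bounding the genus is NP-complete. Burton, de Mesmay and Wagner [2] obtained a similar hardness result for closed non-orientable surfaces. Lackenby [19] brought such results into the 3-sphere, by proving that it is NP-complete to bound the Thurston complexity of an unoriented classical link. The unlinking number and the crossing number of a link have since been shown to be NP-hard [17, 23, 24].

These results in the 3-sphere all use links with many components. For classical *knots*, hardness is known for the Jones polynomial [15], for colouring invariants [18], and for the number of Reidemeister moves needed to untangle a diagram [23]. We know of no earlier hardness result for surfaces spanning a classical knot. There is an obstacle: bounding the Seifert genus of a classical knot is in NP ∩ co-NP [1, 20]. So Lackenby's problem cannot be NP-hard for knots unless NP = co-NP.

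Lackenby's reduction uses one link component for each variable and one satellite torus for each constraint. We show that the tori can be dispensed with, and that once non-orientable surfaces are admitted, a single component is enough as well.

**Upper bound for the crosscap number of a classical knot**

A *spanning surface* for a knot $K\subset S^3$ is a compact connected embedded surface with boundary $K$. Let $\beta(K)$ be the least first Betti number of a spanning surface. The *crosscap number* $\gamma(K)$, introduced by Clark [5], is the least first Betti number of a non-orientable one. Jaco, Rubinstein, Spreer and Tillmann [14] gave an algorithm to compute it, completing work of Burton and Ozlen [3].

The input to our decision problem is a diagram of $K$ and an integer $k$. The question is whether $\gamma(K)\le k$.

**Theorem 1.1.** *The problem* UPPER BOUND FOR THE CROSSCAP NUMBER OF A CLASSICAL KNOT *is NP-complete. It is NP-hard even for hyperbolic knots. Moreover, there is an $\epsilon>0$ such that it is NP-hard to approximate the crosscap number of a hyperbolic knot within a factor of $1+\epsilon$. All three statements also hold with $\beta$ in place of $\gamma$.*

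For a non-trivial knot, $\beta(K)-1$ is the least value of $\max\{0,-\chi(S)\}$ over all spanning surfaces $S$. So the version with $\beta$ is Lackenby's problem for one-component links, with the requirement of orientability removed.

**Upper bound for the Thurston complexity of an unoriented alternating link**

The *Thurston complexity* of a surface is the sum of $\max\{0,-\chi\}$ over its components. For an unoriented link $L$, let $\chi_-(L)$ be the least Thurston complexity of an orientable surface in $S^3$ with boundary $L$ and no closed components. Theorem 1.1 of [19] states that deciding whether $\chi_-(L)\le k$ is NP-complete. Our second result contains that theorem.

**Theorem 1.2.** *Deciding whether $\chi_-(L)\le k$ is NP-complete even when $L$ is hyperbolic and is given by a reduced prime alternating diagram.*

Several ingredients come from earlier work. The idea of controlling a spanning surface by knotting the tubes through which its boundary runs is from [19]. We replace the knotted tubes by Myers' excellent tangles [26]. Bounding the Euler characteristic by pairing up the letters of a word in a free group is a classical method; see Culler [7]. The corresponding problems about singular surfaces in free groups are NP-complete [12, 16], but those results do not supply embedded surfaces. Our proof of membership in NP adapts the method of Jaco and Oertel [13], and Lemma 2.1 is a version of Theorem 1 of [14] for a different class of triangulations.

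**Unresolved issues**

We do not know whether the crosscap number can be approximated within some constant factor in polynomial time. The bound $k$ grows in our reduction, so we also leave open the complexity of the problem for fixed $k$.

## 2. The crosscap number of a classical knot

This section contains the proof of Theorem 1.1. We deal first with membership in NP and then with hardness. The two parts are independent. Throughout, $X$ is the exterior of $K$, and a spanning surface is *minimal* if its first Betti number is $\beta(K)$.

Adding a half-twisted band shows that $\gamma(K)\le\beta(K)+1$. Hence $\gamma(K)\le k$ if and only if either $\beta(K)\le k-1$, or $\beta(K)=k$ and some minimal surface is non-orientable. Let $S_0$ be a minimal surface, chosen to be non-orientable if possible. For both problems, it suffices to certify that $K$ bounds a surface homeomorphic to $S_0$.

Suppose that the diagram has $c$ crossings, and let $s\in\mathbb Z$ be the boundary slope of $S_0$. By Gordon and Litherland [10], the signature $\sigma(K)$ differs by $\pm s/2$ from the signature of a symmetric form on $H_1(S_0)$. Both $|\sigma(K)|$ and $\beta(K)$ are at most $c$, so $|s|\le 4c$. We include $s$ in the certificate.

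As in Section 2 of [19], one can then build in polynomial time a triangulation of $X$ and a normal curve $\lambda\subset\partial X$ of slope $s$ that meets each edge at most once. (Place a curve of this slope in the 1-skeleton, subdivide barycentrically, and push the curve to one side.) Let $\mathcal S$ be the set of properly embedded surfaces in $X$ that have boundary $\lambda$ and are homeomorphic to $S_0$.

**Lemma 2.1.** *$\mathcal S$ contains a fundamental normal surface.*

*Proof.* Members of $\mathcal S$ are incompressible, since compressing and deleting any closed component would increase $\chi$. The *weight* of a surface is its number of intersections with the 1-skeleton. Since $X$ is irreducible and $\lambda$ meets each edge at most once, the usual normalisation procedure fixes $\lambda$. So some member of $\mathcal S$ of least weight is normal.

Its normal disc types form a branched surface $\mathcal B$, which carries exactly the normal surfaces made from these disc types [8]. Give $\mathcal B$ a metric. For a surface transverse to the fibres of $N(\mathcal B)$, define its *size* to be the pair consisting of its weight and the area, with multiplicity, of its projection to $\mathcal B$. Order sizes lexicographically. Let $S$ have least size among the members of $\mathcal S$ carried by $\mathcal B$.

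Suppose that $S=F+G$ with $F$ and $G$ non-empty. Because $\lambda$ is connected and meets each edge at most once, we may assume that $\partial F=\lambda$ and that $G$ is closed. We place $F$ and $G$ in the usual way: transverse to the fibres and to each other, with every double curve meeting the 2-skeleton. Among all such decompositions, choose one with the least number $p$ of double curves. As $S$ is connected, every component of $F$ or $G$ contains a double curve. It follows that $F$ and $G$ are connected, since otherwise one component and the sum of all the rest would give a decomposition with fewer double curves.

The pieces into which the double curves cut $F$ and $G$ are the *patches*. Each has positive size. The double curves are two-sided in $G$, which is a closed surface in $S^3$, and hence also in $F$. Making the regular switch along all of them gives $S$. If the irregular switch is made along one of them instead, some face contains an arc with both ends on the same edge [21, Lemma 3.2.12]. Such an arc allows the weight to be reduced. Therefore:

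(∗) *The surface obtained by making the irregular switch along exactly one double curve has no component in $\mathcal S$.*

We claim that no patch is a disc. Otherwise, let $D$ be a disc patch of least size. Its double curve gives two curves in $S$, joined by a vertical annulus. One is $\partial D$. The other bounds a disc $D'$, made from the annulus and a parallel copy of $D$. By incompressibility, it also bounds a disc $D^*\subset S$.

Suppose that $D$ and $D^*$ leave the annulus on opposite sides. If they are disjoint, the irregular switch interchanges them. If $D\subset D^*$, it splits off a closed surface and replaces $D^*$ by $D$. Both outcomes contradict (∗).

So they leave on the same side. Then $(S-D^*)\cup D'$ is a member of $\mathcal S$ carried by $\mathcal B$, and so the size of $D^*$ is at most that of $D$. But $D^*$ contains a disc patch, so by the choice of $D$ it is itself a patch. Exchanging $D$ and $D^*$ between $F$ and $G$ now reduces $p$. This proves the claim.

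Thus every patch has $\chi\le0$. So $\chi(G)\le0$ and $\chi(F)\ge\chi(S)$, and minimality forces equality in both. Since $F$ has smaller weight than $S$, it is not in $\mathcal S$. By the choice of $S_0$, it follows that $F$ is orientable and $S$ is not. Also, $G$ is a torus, and its patches are annuli.

Orient $F$ and $G$. Form a bipartite graph with a vertex for each patch and two edges for each double curve, recording how the patches are joined in $S$. Call an edge *bad* if the orientations disagree across it. The two edges of a double curve are both bad or both good, and changing the switch there reverses this status. As $S$ is non-orientable, there is a cycle $Z$ with an odd number of bad edges.

Suppose that $Z$ uses both or neither of the edges of some double curve. After the irregular switch there, we still have a mod 2 cycle with an odd number of bad edges, so the new surface is non-orientable. Its closed components lie in $S^3$ and are unions of patches, so they are orientable and have $\chi\le0$. The remaining component is therefore in $\mathcal S$, contrary to (∗). Hence $Z$ uses exactly one edge of each double curve. In particular, $p$ is even.

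Let $W$ be the side of $G$ that misses $\partial X$. Replace $F\cap W$ by $p/2$ alternate patches of $G$, and discard closed components. The result has Euler characteristic at least $\chi(F)-\chi(F\cap W)$. By minimality, $F\cap W$ consists of annuli. Each separates $W$, because together with an annulus of $G$ it forms a closed surface in $S^3$. So one of them, $A$, has the same boundary as a patch $A'$ of $G$.

The vertices $A$ and $A'$ have valence two. Consider either curve of $\partial A$. If the regular switch there joins $A$ to $A'$, then $Z$ visits both or neither of these vertices. If it does not, then $Z$ visits exactly one. So $A$ is joined to $A'$ along both curves or along neither. In the first case, $S$ has a closed component. In the second, exchanging $A$ and $A'$ between $F$ and $G$ reduces $p$. Both are impossible. $\square$

In a triangulation with $t$ tetrahedra, the co-ordinates of a fundamental surface have $O(t)$ binary digits [11]. The vector of the surface in Lemma 2.1 completes the certificate. The verifier checks the matching equations, the quadrilateral constraints and the boundary, and computes the Euler characteristic. Connectedness and orientability can be tested in polynomial time by the algorithm of [1]. So both problems are in NP.

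We now turn to hardness. Let $\alpha(\Gamma)$ be the largest size of an independent set of vertices in a graph $\Gamma$. For simple cubic graphs, deciding whether $\alpha(\Gamma)\ge a$ is NP-complete [9]. There is also a $\delta>0$ for which it is NP-hard to estimate $\alpha(\Gamma)$ with relative error at most $\delta$ [4]. Fix such a graph $\Gamma$, with $n$ vertices. We will construct a curve $K$ on the boundary of a handlebody $H$, and then embed $H$ in $S^3$.

Form a graph $\Gamma'$ by replacing each vertex of $\Gamma$ by two non-adjacent *twins*, and each edge by all four edges between the corresponding pairs. Then $\Gamma'$ has $2n$ vertices, each of valence six, and $m=6n$ edges. An independent set stays independent when twins of its members are added. Hence $\alpha(\Gamma')=2\alpha(\Gamma)$.

For each vertex $v$ of $\Gamma'$, take an oriented ball $B_v$ with six discs spaced around its equator. On the boundary of each disc, mark four points NW, NE, SE and SW. Join NE and SE on each disc to NW and SW respectively on the next, by disjoint arcs in $\partial B_v$. The four points of a disc can be paired in three ways:

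- *horizontal*: NW with NE, and SW with SE;
- *vertical*: NW with SW, and NE with SE;
- *diagonal*: NW with SE, and NE with SW.

For each edge $uv$ of $\Gamma'$, attach a 1-handle, compatibly with the orientations, from an unused disc on $B_u$ to an unused disc on $B_v$. Run four parallel arcs along it, joining the marked points. We do this with a quarter turn, so that *the horizontal pairing at either foot corresponds to the vertical pairing at the other*. Call these handles *thick*. The arcs now form $\ell\le24n$ disjoint simple closed curves.

Let $r$ be whichever of $\ell-1$ and $\ell$ is even. We attach $r$ *thin* 1-handles, again respecting orientations. The feet of each are small discs centred on the curves, in the spheres $\partial B_v$. We delete the two arcs inside the feet and join their ends by two parallel arcs along the handle. The first $\ell-1$ thin handles are used to merge the curves into one. If there is a further thin handle, we choose the way of joining the ends that keeps the curve connected.

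The result is a simple closed curve $K$. It meets every ball, so the union $H$ of the balls and handles is connected. It is a handlebody of genus $g=m+r-2n+1\ge3$.

To embed $H$, we use two results of Myers [26]. A compact connected orientable 3-manifold other than a ball is *excellent* if it is irreducible and boundary-irreducible, it contains a two-sided properly embedded incompressible surface, and each connected properly embedded incompressible surface with $\chi=0$ is boundary-parallel.

**(M1)** [26, Theorem 1.1] Any non-empty finite collection of disjoint properly embedded arcs in a ball is homotopic, relative to its endpoints, to a tangle with excellent exterior.

**(M2)** [26, Lemma 2.1] Suppose that a compact connected 3-manifold is cut into excellent pieces along a two-sided properly embedded surface whose components have $\chi<0$. Suppose that the copies of this surface, and the rest of the boundary, are incompressible in the pieces. Then the manifold is excellent.

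Take a row of cubes $Q_1,Q_1',Q_2,\dots,Q'_{g-2},Q_{g-1}$. In each $Q_i$, put two arcs running from the left face to the right face. In each $Q'_i$, put three arcs: one from the left face to the floor, one from the left face to the right face, and one from the floor to the right face. Match the endpoints so that the arcs form $g$ strings, with strings $i$ and $i+1$ passing through $Q_i$. By (M1), we may take the tangle in every cube to have excellent exterior. Only two tangles are needed, and they do not depend on $\Gamma$.

Neighbouring tangle exteriors meet in pairs of pants. Each boundary curve of these pairs of pants is non-separating in the boundaries of both adjacent tangle exteriors, and those boundaries are incompressible. So (M2) applies, and the exterior $E$ of the whole $g$-string tangle is excellent.

Let $\Sigma$ be the spine of $H$, with a vertex for each ball and an edge for each handle. A maximal tree in $\Sigma$ expresses $H$ as a single ball $B$ with $g$ handles attached. Embed $H$ in $S^3$ so that $B$ is the outside of the row of cubes and these $g$ handles are neighbourhoods of the strings. Then $H$ has exterior $E$, and $K$ becomes a classical knot.

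A diagram of $K$ can be drawn in polynomial time. The arcs of $K$ on $\partial B$ form a plane graph with $O(n)$ edges, whose vertices are the $2g$ feet. Draw this graph, using polynomially many line segments, on the boundary of a large box around the row. Join the feet to the ends of the strings by a braid with $O(g^2)$ crossings in the intervening shell. This does not change the homeomorphism type of $E$. Finally, run two or four parallel strands along each string, with at most one extra turn to match up their ends.

**Proposition 2.2.** *The knot $K$ is hyperbolic, and*
$$\gamma(K)=\beta(K)=6n+r+1-4\alpha(\Gamma).$$

This implies the rest of Theorem 1.1. Indeed, $\alpha(\Gamma)\ge a$ if and only if $\gamma(K)\le 6n+r+1-4a$. Also, $\alpha(\Gamma)\ge n/4$, so $\gamma(K)\le31n\le124\,\alpha(\Gamma)$. An estimate of $\gamma(K)$ with relative error $\epsilon$ therefore gives an estimate of $\alpha(\Gamma)$ with relative error at most $31\epsilon$.

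The proof of the proposition uses three lemmas. The first is combinatorial. A *pairing* $\tau$ is a division into pairs of the strands of $K$ along each handle. It has $2m+r$ pairs in all. It is *planar* if it is not diagonal on any thick handle. On each $\partial B_v$, take the arcs of $K$ and join their ends abstractly at each foot, as prescribed by $\tau$. Let $|\tau|$ be the total number of circles obtained.

**Lemma 2.3.** *Every pairing satisfies $|\tau|\le m+4\alpha(\Gamma)$, and some planar pairing attains this bound.*

*Proof.* At the foot of a thin handle, the only pairing restores the deleted arc. So we may ignore thin handles.

Let $k_v$ and $x_v$ be the numbers of vertical and diagonal feet on $B_v$. If $k_v\ge1$, then $B_v$ contributes $k_v$ circles, one between each vertical foot and the next. If $k_v=0$, it contributes $e_v$ circles, where $e_v=2$ for even $x_v$ and $e_v=1$ for odd $x_v$. Let $I=\{v:k_v=0\}$. A thick handle that is not diagonal has exactly one vertical foot. So $\sum_v k_v=m-\frac12\sum_vx_v$, and
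$$|\tau|=m-\tfrac12\sum_v x_v+\sum_{v\in I}e_v\ \le\ m+\sum_{v\in I}\left(e_v-\tfrac12x_v\right).$$
The last summand is $2$ when $x_v=0$, at most $1$ when $x_v\in\{1,2\}$, and at most $0$ otherwise. Let $I_0$ and $J$ be the sets of vertices of $I$ of the first and second kinds. Then
$$|\tau|\le m+2|I_0|+|J|.$$

An edge with both ends in $I$ is diagonal. Hence a vertex of $I_0$ has no neighbour in $I$, and a vertex of $J$ has at most two. So $J$ spans a disjoint union of paths and cycles.

Suppose that $v$ lies on one of the odd cycles, with neighbours $a$ and $b$ there. Then its twin $v^*$ is not in $I$. For otherwise $v^*$ would lie on the same cycle, since $a$ has only two neighbours in $I$, and this cycle would be the 4-cycle $v,a,v^*,b$.

Now select the following vertices:

- all of $I_0$;
- from each path or even cycle, an independent set containing at least half of its vertices;
- from each odd cycle, of length $q$ say, $(q-1)/2$ independent vertices together with their twins.

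The selected set is independent. Since $q-1\ge q/2$, it has at least $|I_0|+|J|/2$ members. Therefore $|\tau|\le m+2\alpha(\Gamma')=m+4\alpha(\Gamma)$.

Conversely, take a largest independent set in $\Gamma'$. No thick handle has both feet on its balls, so there is a planar pairing that is horizontal at every thick foot on these balls. The formula for $|\tau|$ gives $|\tau|\ge m+2\alpha(\Gamma')$. $\square$

Let $Y_i$ be the exterior of the tangle in $Q_i$, with an open collar of its boundary removed. It is an excellent manifold in the interior of $E$, and its boundary has genus two. Let $Y=Y_1\cup\dots\cup Y_{g-1}$.

**Lemma 2.4.** *Each $\partial Y_i$ is $\pi_1$-injective in $S^3-K$, and $K$ is hyperbolic.*

*Proof.* The surface $P=\partial H\cap X$ cuts $X$ into copies of $H$ and $E$. In the boundary of each, the complement of $P$ is an annular neighbourhood of $K$.

We first show that $P$ is incompressible in $H$, by Whitehead's cut vertex argument. Regard the $B_v$ as the result of cutting $H$ along the co-cores of all the handles. The feet and the arcs of $K$ on $\partial B_v$ form a plane graph, which is a subdivision of a hexagon with doubled edges. This graph is connected, with no loop and no cut vertex. So each face is a disc that meets each vertex in at most one corner.

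Suppose there is a compressing disc, and choose it to meet the co-cores minimally. If it misses them, its boundary lies in a face and is trivial. Otherwise, an outermost arc of intersection cuts off a subarc of its boundary that lies in a face, with both ends on the same vertex. These ends lie in the same corner, so the subarc can be pushed across the co-core. This contradicts minimality.

It follows that $K$ is essential in $\partial H$. Since $E$ is boundary-irreducible, $P$ is incompressible in $E$ too. The inclusions $\partial Y_i\subset Y_i\subset E\subset X$ are therefore all $\pi_1$-injective, the middle one because the pairs of pants are incompressible.

Now let $T$ be an incompressible torus in $X$, meeting $P$ minimally. Neither $H$ nor $E$ contains an incompressible torus, so $P$ cuts $T$ into incompressible annuli. Each annulus in $E$ is parallel to an annulus in $\partial E$. By minimality, the latter does not lie in $P$, and so it contains $K$. Hence all curves of $T\cap P$ are parallel to $K$ in $\partial H$.

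Let $A$ be one of the annuli in $H$. Since $H$ is a handlebody, $A$ is boundary-compressible. Boundary-compressing it gives a disc that can be made disjoint from $\partial A$, and hence from $K$. This disc is inessential because $P$ is incompressible. So $A$ is boundary-parallel, and again the parallel annulus contains $K$.

Thus the annuli on each side of $P$ are nested around $K$. The two innermost ones have the same boundary, so their union is $T$. Hence $T$ is boundary-parallel.

Finally, $\pi_1(X)$ contains the closed surface group $\pi_1(\partial E)$. The group of a torus knot or the unknot is virtually free modulo its centre, so it has no such subgroup. By Thurston's theorem [27], a knot that is not trivial, a torus knot or a satellite is hyperbolic. $\square$

The next lemma is where we use the fact that $\partial Y_i$ has genus two.

**Lemma 2.5.** *Suppose that every loop in $Y$ has even linking number with $K$. Then some minimal spanning surface for $K$ is disjoint from $Y$.*

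*Proof.* Choose a minimal surface $S$, transverse to $\partial Y$, with the fewest curves of intersection. If some curve bounded a disc in $\partial Y$, we could surger $S$ along an innermost such disc and discard any closed component. This would remove a curve without decreasing $\chi$. So all the curves are essential in $\partial Y$. By Lemma 2.4, none bounds a disc in $S$. Hence the pieces into which they cut $S$ and $\partial Y$ all have $\chi\le0$.

Suppose that $F=S\cap Y_i$ is non-empty. If $\chi(F)=0$, each component of $F$ is incompressible with zero Euler characteristic, and so is boundary-parallel. An isotopy then reduces the number of curves. Therefore $\chi(F)\le-1$.

By hypothesis, every generic loop on $\partial Y_i$ crosses $\partial F$ an even number of times. So $\partial F$ divides $\partial Y_i$ into two subsurfaces, possibly disconnected, each with boundary $\partial F$. Their Euler characteristics sum to $-2$. One of them, $R$, therefore satisfies
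$$\chi(R)\ge-1\ge\chi(F).$$
Replace $F$ by $R$, push the result off $Y_i$, and discard closed components. The discarded components have $\chi\le0$. We obtain a minimal surface with fewer curves of intersection, which is a contradiction. $\square$

*Proof of Proposition 2.2.* Hyperbolicity is part of Lemma 2.4.

Let $\tau$ be a planar pairing with $|\tau|=m+4\alpha(\Gamma)$. Realise it by disjoint chords in the co-cores of the handles, and cut $H$ along these co-cores. On the boundary of each resulting ball, the chords and the arcs of $K$ form disjoint simple closed curves. These bound disjoint properly embedded discs in the ball. Gluing the discs along the chords gives an embedded surface in $H$ with boundary $K$. Every disc meets $K$, so the surface is connected. Its Euler characteristic is $|\tau|-(2m+r)$. Hence
$$\beta(K)\le m+r+1-4\alpha(\Gamma).$$

This surface misses $Y$, so every loop in $Y$ has even linking number with $K$. By Lemma 2.5, there is a minimal surface $S$ in $M=S^3-\operatorname{int}(Y)$.

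Each of the $g$ strings passes through some cube $Q_i$. Take a cross-sectional disc of its handle in that cube, and extend it across the collar to $\partial Y_i$. This gives $g$ disjoint properly embedded discs in $M$, which cut $H$ into a ball. They define a map from $M$ to a wedge of $g$ circles, whose restriction to $H$ is a homotopy equivalence. So every map defined on $H$ extends over $M$, first up to homotopy and then, by homotopy extension, exactly. Apply this to the collapse $H\to\Sigma$ under which the preimages of the midpoints of the edges are the co-cores. Let $\phi\colon S\to\Sigma$ be the restriction of the extension.

After a homotopy fixed on $K$, the map $\phi$ is transverse to the midpoints. Their preimage consists of $2m+r$ arcs and possibly some closed curves. The endpoints of the arcs define a pairing $\tau'$, which need not be planar.

Cut $S$ along the arcs. Each side of an arc maps to one side of the corresponding midpoint. So the boundary of the cut surface consists of exactly the $|\tau'|$ circles associated with $\tau'$. Each of its components has non-empty boundary and Euler characteristic at most one. By Lemma 2.3,
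$$\chi(S)+2m+r\ \le\ |\tau'|\ \le\ m+4\alpha(\Gamma).$$
Thus $\beta(K)=1-\chi(S)\ge m+r+1-4\alpha(\Gamma)$, and equality holds.

Since $m=6n$ and $r$ are even, $\beta(K)$ is odd. An orientable surface with one boundary component has even first Betti number. So every minimal surface is non-orientable, and $\gamma(K)=\beta(K)$. $\square$

## 3. The Thurston complexity of an unoriented alternating link

We now prove Theorem 1.2. The problem is in NP by [19, Theorem 1.1]. For hardness, let $\Gamma$ be a simple graph with $n\ge3$ vertices. Let $u(\Gamma)$ be the least number of monochromatic edges in a 2-colouring of its vertices. Deciding whether $u(\Gamma)\le k$ is a restatement of the NP-complete problem SIMPLE MAX CUT [9].

Let $D_0$ be the standard diagram of the closure of the $n$-string braid
$$\left(\sigma_1\sigma_2^{-1}\sigma_3\sigma_4^{-1}\cdots\sigma_{n-1}^{\pm1}\right)^n.$$
It is connected and alternating, and its number of crossings $N=n(n-1)$ is even. Its projection is that of a full twist. So it has $n$ components, any two of which cross twice. Label the components by the vertices of $\Gamma$.

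For each edge of $\Gamma$, choose one crossing $\sigma_i^{\pm1}$ between the two corresponding components, and replace it by $\sigma_i^{\pm(N+1)}$. This produces, in polynomial time, an alternating diagram $D$ of an $n$-component link $L(\Gamma)$.

**Proposition 3.1.** *The diagram $D$ is reduced and prime, the link $L(\Gamma)$ is hyperbolic, and*
$$N\,u(\Gamma)<\chi_-(L(\Gamma))<N\,(u(\Gamma)+1).$$

Theorem 1.2 follows, since $u(\Gamma)\le k$ if and only if $\chi_-(L(\Gamma))\le N(k+1)$.

*Proof.* The faces of $D_0$ lie in $n+1$ columns. Columns $0$ and $n$ are single faces, and every other column $i$ is cut into $n$ faces by the crossings $\sigma_i^{\pm1}$. So four distinct faces meet at each crossing.

Only faces in adjacent columns share edges. Between two inner columns there is a cycle of $2n$ edges. Each face on either side occupies two consecutive edges, and the two sides are offset by one. A face in column $1$ or $n-1$ meets the adjacent outer face in a single edge. Hence no two faces share more than one edge.

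Passing to $D$ only inserts bigons, each meeting one face on its left and one on its right. Both properties are preserved, so $D$ is reduced and prime. By Menasco [22], a connected reduced prime alternating diagram represents either a $(2,q)$ torus link or a hyperbolic link. As $n\ge3$, the link $L(\Gamma)$ is hyperbolic.

An orientation $o$ of the link corresponds to a 2-colouring of $\Gamma$, according to whether each component runs with or against the braid. Let $u(o)$ be the number of monochromatic edges. Let $s(o)$ and $s_0(o)$ be the numbers of Seifert circles of $D$ and $D_0$, and let $c$ be the number of crossings of $D$.

By Crowell [6] and Murasugi [25], the Alexander polynomial of the oriented link is non-zero and has breadth $c-s(o)+1$. So every Seifert surface inducing $o$ is connected and has $-\chi\ge c-s(o)$. Seifert's algorithm attains this bound. Therefore
$$\chi_-(L(\Gamma))=\min_o\,(c-s(o)).$$

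Each edge of $\Gamma$ adds $N$ crossings to $D_0$. If its two strands run in the same direction, the Seifert circles are unchanged. If they run in opposite directions, $N$ new Seifert circles appear. Hence
$$c-s(o)=N\,u(o)+\big(N-s_0(o)\big).$$
The last term is less than $N$. It is positive, because it equals $-\chi$ of a connected surface with $n\ge3$ boundary components. Minimising over $o$ completes the proof. $\square$

## 4. Conclusion

The difficulty of finding a simplest spanning surface in the 3-sphere is already present for hyperbolic alternating links when the surface must be orientable, and for hyperbolic knots when it need not be. This separates two invariants with very similar definitions. Lower bounds on the genus of a classical knot always have certificates that can be checked in polynomial time [20]. By Theorem 1.1, the same is true of the crosscap number only if NP = co-NP.
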